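\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
{\bf DEGREES OF TRANSIENCE AND THE PHASE TRANSITION\\ OF PLANE ROTATORS ON GROUPS}\\[.4cm]
(Claude. Autonomous unpublished manuscript)
\end{center}

\begin{abstract}
We consider the XY ferromagnet whose couplings are the jump probabilities of an arbitrary symmetric random walk on a countable amenable group. Recurrence is known to exclude symmetry breaking. We prove the converse up to an iterated logarithm: the symmetry is broken at low temperature whenever the last exit time $L$ of the walk from the origin satisfies $\mathbb E\log\log(e^e+L)<\infty$. For walks with a positive degree of transience we prove, without reflection positivity, a bound of infrared type at every temperature above the critical one. We deduce that the transition is sharp for every walk of degree greater than one. It is also sharp for all transient hierarchical $c^j$-random walks, and for all couplings on $\Z$ comparable to $|x|^{-1-\alpha}$, $0<\alpha<1$.
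\end{abstract}

\noindent{\bf Mathematics Subject Classifications (2020):} 60K35, 82B20, 82B26, 60B15, 60G50.

\medskip
\noindent{\bf Key words:} degree of transience, last exit time, hierarchical random walk, XY model, Mermin--Wagner theorem, infrared bound, sharp phase transition.

\tableofcontents

\section{Introduction}

Dawson, Gorostiza and Wakolbinger \cite{DGW} measure the transience of a random walk by its \emph{degree} $\gamma$. This is the supremum of the $\zeta>-1$ with $\int^\infty t^\zeta p_t\,dt<\infty$, where $p_t$ is the return probability. Their guiding idea is that the degree, refined at the borders $\gamma=0,1,\dots$, governs the large scale behaviour of interacting systems built on the walk, whether the space is Euclidean or hierarchical. They illustrate this with branching systems, whose moments can be computed. Here we develop the idea for a system with a phase transition and no closed moment equations: the plane rotator, or XY, model whose couplings are the jump probabilities of the walk.

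This model has two critical inverse temperatures. Above $\beta_c$ the rotation symmetry is spontaneously broken, and below $\beta_\chi\le\beta_c$ the susceptibility is finite. The basic questions are for which walks $\beta_c<\infty$, and for which walks the transition is \emph{sharp}, that is, $\beta_\chi=\beta_c$.

For recurrent walks $\beta_c=\infty$, by the general form of the Mermin--Wagner theorem \cite{BPK,MW}. For reflection positive couplings the converse follows from the infrared bound \cite{FSS,FILS}, but reflection positivity is a rigid algebraic condition. Other proofs of order use the geometry of $\Z^d$, $d\ge3$ \cite{FS82,GS}, or an exact hierarchical structure \cite{Dy,KP,BM}. A general converse has been argued in the physics literature \cite{BCV}; we know of no rigorous version of that argument. For percolation, a phase transition has been derived from random walk estimates alone in \cite{DGRSY,EST}.

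Sharpness is classical for the Ising model \cite{ABF}. For rotators it fails on $\Z^2$, because of the Berezinskii--Kosterlitz--Thouless phase \cite{FS81}, and it is listed as open in all dimensions $d\ge3$ in \cite{DC,DL}. Near-critical estimates on the high temperature side, for sufficiently spread-out couplings in $d>4$, were obtained in \cite{DMPS}.

We take any symmetric walk on a countable amenable group, for instance an Abelian group. Our results are the following.

\smallskip
\emph{Symmetry breaking} (Theorem \ref{th:order}). With an absolute constant $C$,
\[
\beta_c\le C\int_0^\infty p_t\,\log\Big(2+\log\frac1{p_t}\Big)\,dt .
\]
Let $L$ be the last exit time from the origin. Then there is no order if $L=\infty$, and there is order at low temperature if $\mathbb E\log\log(e^e+L)<\infty$. Nothing is assumed about moments or regularity of the jumps. The criterion reaches far into the border case $\gamma=0$, and it decides every member of the critical family of hierarchical walks in \cite[Example 3.2.6]{DGW}.

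\smallskip
\emph{An infrared bound} (Theorem \ref{th:IR}). Suppose $p_t=O(t^{-\mu})$ with $\mu>1$. For $\beta<\beta_c$, the $v$-th largest value of the two-point function is at most
\[
\frac{C\log v}{\beta_c-\beta}\;v^{-(1-1/\mu)},\qquad v\ge2 .
\]
The exponent is that of the Green function. On $\Z^d$, with $\mu=d/2$ and $v=|x|^d$, the last factor is $|x|^{2-d}$.

\smallskip
\emph{Sharpness} (Theorems \ref{th:sharp} and \ref{th:long}). We have $\beta_\chi=\beta_c$ for every walk of degree $\gamma>1$. We also have it for couplings comparable to $\|x\|^{-d-\alpha}$, $0<\alpha<\min(1,d)$, on Abelian groups of volume growth $R^d$. The latter class contains all transient hierarchical $c^j$-random walks and the whole transient range of power laws on $\Z$. In particular it contains walks of arbitrarily small positive degree, where the critical behaviour is not expected to be of mean-field type.

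\smallskip
These results have limits. We do not remove the iterated logarithm. The infrared bound degenerates at $\beta_c$. Sharpness is not proved for general walks with $0<\gamma\le1$, such as simple random walk on $\Z^3$. The proofs use Ginibre's inequalities \cite{Gi} and do not apply to spins with three or more components.

The method compares the model in zero field with the same model in a small field $h$. A Cauchy--Schwarz inequality in Ginibre's duplicated variables bounds the gradient of the zero-field two-point function by two derivatives with respect to $\beta$. The integrals of these derivatives are at most $1$ and $2h$. Hence the two-point function has small Dirichlet energy at most temperatures, and transience keeps it from decaying. The inequality is a quadratic relative of Lebowitz's inequality for the Ising model \cite{Le} and of its versions for rotators \cite{BFL,MMP}. The idea of integrating such an inequality in $\beta$ appears in \cite{LP}.

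Section 2 collects the inequalities. Section 3 proves symmetry breaking and the infrared bound, Section 4 proves sharpness, and Section 5 treats hierarchical and Euclidean examples. The letters $c,C$ denote positive constants that may change from line to line.

\section{Random walks and plane rotators}

\subsection{Degree and spectral profile}

Let $S$ be a countably infinite amenable group with identity $o$. Let $J$ be a symmetric probability on $S\setminus\{o\}$, and put $J_{ab}=J(a^{-1}b)$. The walk jumps at rate one according to $J$, and $p_t=p_t(o,o)$. Its Dirichlet form is
\[
\En(\varphi)=\sum_{\{a,b\}}J_{ab}(\varphi(a)-\varphi(b))^2 .
\]
If the walk is transient, its last exit time $L$ from $o$ has density proportional to $p_t$.

\begin{definition}
Let $\lambda(v)$ be the infimum of $\En(\varphi)/\|\varphi\|_2^2$ over the nonzero $\varphi$ supported on at most $v$ points. Put
\[
a_j=\frac1{2^j\lambda(2^{j+1})}\quad(j\ge0),\qquad
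I=\int_0^\infty p_t\log\Big(2+\log\frac1{p_t}\Big)dt .
\]
\end{definition}

\begin{lemma}\label{l:profile}
(a) For a transient walk, $\sum_ja_j\log(j+2)\le CI$ with $C$ absolute. Moreover $I<\infty$ if $\mathbb E\log\log(e^e+L)<\infty$.

(b) If $p_t=O(t^{-\mu})$ with $\mu>1$, then for $\kappa=1-1/\mu$ and some $C_0$,
\begin{equation}\label{FK}
a_j\le C_0\,2^{-\kappa j},\qquad j\ge0 .
\end{equation}
For a walk of degree $\gamma>0$ this applies to every $\mu\in(1,\gamma+1)$.
\end{lemma}

\begin{proof}
Let $P_t$ be the semigroup, and let $\varphi$ be supported on at most $v$ points. Since $p_t(x,y)\le p_t$,
\[
\|\varphi\|_2^2-t\En(\varphi)\le(\varphi,P_t\varphi)\le vp_t\|\varphi\|_2^2 .
\]
Define $t_j$ by $p_{t_j}=2^{-j-2}$. Then $a_j\le2^{1-j}t_j$, which gives \eqref{FK}. It also gives
\[
\sum_ja_j\log(j+2)\le\int_0^\infty\sum_{j:\,2^{-j}<4p_t}2^{1-j}\log(j+2)\,dt\le CI .
\]
The function $x\log(2+\log(1/x))$ increases on $(0,1]$. So for $t\ge1$ the integrand of $I$ is at most $(p_t+t^{-2})\log(2+2\log t)$, which completes (a). Finally, $p_t$ decreases, so $t^\mu p_t\le\mu\int_0^\infty s^{\mu-1}p_s\,ds$. This completes (b).
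\end{proof}

For bounded $\varphi\ge0$ define
\[
\varphi^*_j=\sup_{|A|=2^j}\min_A\varphi,\qquad
\En_k(\varphi)=\sup_{|A|\le2^k}\ \sum_{\{a,b\}\cap A\neq\emptyset}J_{ab}(\varphi(a)-\varphi(b))^2 .
\]
Thus $\varphi^*_j$ is the $2^j$-th largest value of $\varphi$. The next lemma is the usual truncation argument for Faber--Krahn inequalities (see e.g.\ \cite{Gr}).

\begin{lemma}\label{l:layer}
We have $\sum_{j<k}(\varphi_j^*-\varphi^*_{j+1})^2/a_j\le\En_k(\varphi)$. Consequently, for $i<k$,
\[
(\varphi^*_i-\varphi^*_k)^2\le\En_k(\varphi)\sum_{j\ge i}a_j .
\]
\end{lemma}

\begin{proof}
Put $\psi_j=(\min(\varphi,\varphi_j^*)-\varphi^*_{j+1})_+$. Its support has fewer than $2^{j+1}$ points. If $\varphi^*_j>\varphi^*_{j+1}$, the supremum defining $\varphi^*_j$ is therefore attained, and $\psi_j=\varphi_j^*-\varphi^*_{j+1}$ at $2^j$ points or more. Hence $\En(\psi_j)\ge(\varphi_j^*-\varphi^*_{j+1})^2/a_j$. Along any pair $\{a,b\}$ the increments of all the $\psi_j$ have the same sign. Therefore $\sum_{j<k}\En(\psi_j)\le\En((\varphi-\varphi_k^*)_+)\le\En_k(\varphi)$. The second claim follows by Cauchy--Schwarz.
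\end{proof}

\subsection{The model}

Let $V$ be a finite set with couplings $K_{ab}=K_{ba}\ge0$, $K_{aa}=0$, and fields $h_a\ge0$. The rotator model is the probability on angles $\theta\in(\mathbb R/2\pi\Z)^V$ with density proportional to $e^H$, where
\[
H=\sum_{\{a,b\}}K_{ab}\cos(\theta_a-\theta_b)+\sum_ah_a\cos\theta_a .
\]
Expectation is written $\av\cdot_h$, and $\av\cdot_0$ refers to the same couplings with no field. For $p\in\Z^V$ put $[p]_h=\av{\cos p\cdot\theta}_h$. We identify a vertex with its unit vector in $\Z^V$ and write
\[
m_a=[a]_h,\qquad\Gamma^h(a,b)=[a-b]_h,\qquad\Gamma(a,b)=[a-b]_0,\qquad D_{ab}=\Gamma^h(a,b)-\Gamma(a,b).
\]

Ginibre's inequalities \cite{Gi} state that the variables $\cos p\cdot\theta$ have nonnegative means and covariances. Hence $[p]_h$ is nondecreasing in all couplings and fields, and it does not decrease when vertices are identified. Given all the cosines, the signs of the sines form an Ising ferromagnet, so $\av{\sin\theta_a\sin\theta_b}_h\ge0$. It follows that $\Gamma^h(a,b)\ge m_am_b$.

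Now take $V\subset S$, $K=\beta J$ and a constant field $h$, and let $V\uparrow S$. By monotonicity the expectations converge, and the limits are invariant under left translations. We keep the same notation for the limits, and put $m=m(\beta,h)=m_o$ and $f=f_\beta=\Gamma(o,\cdot)$. We write $f^*_j(\beta)$ for $(f_\beta)^*_j$. Comparison with a single spin gives $m\ge h/3$ for $h\le1$.

\begin{definition}
The spontaneous magnetization and the susceptibility are $m^*(\beta)=\lim_{h\downarrow0}m(\beta,h)$ and $\chi(\beta)=\sum_yf_\beta(y)$. The critical points are
\[
\beta_c=\inf\{\beta:m^*(\beta)>0\},\qquad\beta_\chi=\sup\{\beta:\chi(\beta)<\infty\}.
\]
\end{definition}

Let $X_{ab}\ge0$ be the covariance of $\cos\theta_o$ and $\cos(\theta_a-\theta_b)$ under $\av\cdot_h$. In infinite volume put
\[
F(\beta,h)=\sum_{\{a,b\}}J_{ab}X_{ab},\qquad
\Delta(\beta,h)=\sum_bJ_{ob}D_{ob},\qquad
\Phi(\beta,h)=\int_0^hm(\beta,h')\,dh' .
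\]

\begin{lemma}\label{l:budget}
For $h>0$ and $\beta_0<\beta_1$,
\[
\int_{\beta_0}^{\beta_1}F\,d\beta\le1,\qquad
\int_{\beta_0}^{\beta_1}\frac Fm\,d\beta\le\log\frac1{m(\beta_0,h)},\qquad
\int_{\beta_0}^{\beta_1}\Delta\,d\beta\le2h .
\]
\end{lemma}

\begin{proof}
In finite volume $\partial_\beta m_o=\sum J_{ab}X_{ab}$, so the first two bounds follow from Fatou's lemma.

For the third, let $Z_V$ be the partition function. Differentiating in $\beta$ or in $h$ gives two expressions for the same quantity:
\[
\log\frac{Z_V(\beta_1,h)Z_V(\beta_0,0)}{Z_V(\beta_1,0)Z_V(\beta_0,h)}
=\int_{\beta_0}^{\beta_1}\sum_{\{a,b\}\subset V}J_{ab}D_{ab}\,d\beta
=\int_0^h\sum_{a\in V}\big(m_a(\beta_1,h')-m_a(\beta_0,h')\big)dh' .
\]
Divide by $|V|$ and let $V$ run through a F\o lner sequence. For each finite $A\ni o$, all but $o(|V|)$ points $a\in V$ satisfy $aA\subset V$. At such points the correlations lie between those in $aA$ and those in $S$. Dominated convergence gives $\frac12\int\Delta\,d\beta=\Phi(\beta_1,h)-\Phi(\beta_0,h)\le h$.
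\end{proof}

\begin{lemma}\label{l:block}
If $f^*_k(\beta)>\rho>0$, then $m(\beta,2^{-k}/\rho)\ge\rho/5$.
\end{lemma}

\begin{proof}
Choose $A$ with $|A|=2^k$, and a finite volume in which $\Gamma(o,y)>\rho$ for all $y\in A$. Put $Y=\sum_A\cos\theta_y$ and $h=2^{-k}/\rho$. By rotation invariance and Cauchy--Schwarz,
\[
2\av{Y^2}_0=\Big\langle\Big|\sum_Ae^{i\theta_y}\Big|^2\Big\rangle_0\ge\Big(\sum_A\Gamma(o,y)\Big)^2\ge h^{-2}.
\]
Thus $\av{e^{hY}}_0=\av{\cosh hY}_0\ge5/4$. Put the field $h$ on $A$ only. By convexity of $h\mapsto\log\av{e^{hY}}_0$, the mean of $Y$ is then at least $h^{-1}\log(5/4)$. By monotonicity it is at most $2^km(\beta,h)$.
\end{proof}

\subsection{Two Wronskian inequalities}

In this subsection and the next, $V$ is any finite set with couplings and fields as above, $o\in V$, and $f=\Gamma(o,\cdot)$.

\begin{proposition}\label{p:wr}
For all $a,b\in V$,
\begin{align}
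\big(m_af(b)-m_bf(a)\big)^2&\le2\,[a+b-o]_h\,(X_{ab}+m_oD_{ab}),\label{W1}\\
\big(\Gamma^h(o,a)f(b)-\Gamma^h(o,b)f(a)\big)^2&\le D_{ab}.\label{W2}
\end{align}
\end{proposition}

\begin{proof}
Let $\theta$ and $\theta'$ be independent, with laws $\av\cdot_h$ and $\av\cdot_0$. The map $(u,v)\mapsto(u-v,u+v)$ preserves Haar measure on the torus. So we may write $\theta=u-v$ and $\theta'=u+v$, where $(u,v)$ has density proportional to
\[
\exp\Big(2\sum_{\{a,b\}}K_{ab}\cos(u_a-u_b)\cos(v_a-v_b)+\sum_ah_a(\cos u_a\cos v_a+\sin u_a\sin v_a)\Big).
\]
The power series of this density is a positive combination of terms $\psi(u)\psi(v)$. Hence $B(\varphi,\psi)=2\,\mathbb E[\varphi(u)\psi(v)]$ is a symmetric, positive semidefinite form on real functions.

Write $\mathsf c_k(u)=\cos k\cdot u$ and $\mathsf s_k(u)=\sin k\cdot u$. We have
\[
(p+q)\cdot u-(p-q)\cdot v=p\cdot\theta+q\cdot\theta',\qquad
(p+q)\cdot u+(p-q)\cdot v=q\cdot\theta+p\cdot\theta' .
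\]
Both laws are even, so
\[
B(\mathsf c_{p+q},\mathsf c_{p-q})=[p]_h[q]_0+[q]_h[p]_0,\qquad
B(\mathsf s_{p+q},\mathsf s_{p-q})=[p]_h[q]_0-[q]_h[p]_0 .
\]
Also $[p]_0=0$ unless the coordinates of $p$ sum to zero.

For $\varphi=\mathsf c_{o+a-b}-\mathsf c_{o-a+b}$ and $\psi=\mathsf c_{a+b-o}$ these formulas give
\begin{gather*}
B(\varphi,\psi)=m_af(b)-m_bf(a),\qquad B(\psi,\psi)=[a+b-o]_h,\\
B(\varphi,\varphi)=[o+a-b]_h+[o-a+b]_h-2m_o\Gamma(a,b)=2(X_{ab}+m_oD_{ab}).
\end{gather*}
Cauchy--Schwarz for $B$ is \eqref{W1}.

For $\varphi=\mathsf s_{a-b}$ and $\psi=\mathsf s_{a+b-2o}$, the number $B(\varphi,\psi)$ is the bracket in \eqref{W2}. Moreover $B(\varphi,\varphi)=D_{ab}$ and $B(\psi,\psi)\le1$. This proves \eqref{W2}.
\end{proof}

\subsection{Consequences of the path expansion}

The estimates of this subsection are not needed until subsection \ref{ss:IR}. They come from the expansion of Brydges, Fr\"ohlich and Spencer \cite{BFS}. Part (b) is Simon's inequality \cite{Si}, parts (c) and (d) are Gaussian inequalities, and (e) is a version in a field of the tree bound of \cite{Fr}.

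\begin{lemma}\label{l:paths}
Put $R(x,z)=\delta_{xz}+\frac12\sum_w\Gamma(x,w)K_{wz}$.
\begin{itemize}
\item[(a)] $m_x\le\frac12\sum_y\Gamma(x,y)h_y$. If $h_x=0$, then $m_x\le\frac12\sum_yK_{xy}m_y$.
\item[(b)] If $x\in A$ and $y\notin A$, then $\Gamma(x,y)\le\frac12\sum_{u\in A,\,v\notin A}\Gamma(x,u)K_{uv}\Gamma(v,y)$.
\item[(c)] $0\le[n(a-b)]_h-[n(a-b)]_0\le n^2m_am_b$ for $n\ge1$.
\item[(d)] $[a+b-o]_h\le m_bf(a)+m_af(b)+m_am_bm_o$.
\item[(e)] $D_{ab}\ge m_am_b-\sum_zR(a,z)R(b,z)\,m_z\big(m_z+h_z+\sum_wK_{zw}m_w\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\ell\in[0,1]^V$ take spins $\phi_x=\sqrt{\ell_x}e^{i\theta_x}$ and $H=\sum K_{ab}\,\mathrm{Re}\,\phi_a\bar\phi_b+\sum h_a\mathrm{Re}\,\phi_a$. Let $Z_h(\ell)$ be the integral of $e^H$ over the angles, and $\av\cdot_{h,\ell}$ the expectation. Set $Z_h(\ell)=0$ if some coordinate of $\ell$ is negative. For a polynomial $P$ in $\phi,\bar\phi$, Stokes' formula on the disc $|\phi_x|^2\le\ell_x$ gives
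\begin{equation}\label{step}
Z_h(\ell)\av{\phi_xP}_{h,\ell}=\int_0^\infty Z_h(\ell-s\delta_x)\Big\langle\frac{\partial P}{\partial\bar\phi_x}+\frac{h_x}2P+\sum_y\frac{K_{xy}}2\phi_yP\Big\rangle_{h,\ell-s\delta_x}ds .
\end{equation}
Let $\nu_{xy}$ be the measure on paths $\omega$ from $x$ to $y$ which gives weight $K_{uv}/2$ to each step $u\to v$, and Lebesgue measure to the holding time of each visit. Let $t\in[0,\infty)^V$ be the vector of total holding times, and put $\nu_{x*}=\frac12\sum_yh_y\nu_{xy}$. Iteration of \eqref{step} yields
\begin{equation}\label{path}
Z_h(\ell)\av{\phi_xP}_{h,\ell}=\sum_y\int Z_h(\ell-t)\Big\langle\frac{\partial P}{\partial\bar\phi_y}\Big\rangle_{h,\ell-t}d\nu_{xy}+\int Z_h(\ell-t)\av P_{h,\ell-t}\,d\nu_{x*}.
\end{equation}
The remainder after $n$ steps is $O(C^n/n!)$, since the total time is at most $|V|$. The same formula holds with $\phi$ and $\bar\phi$ exchanged.

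Put $W_h(t)=Z_h(1-t)/Z_h(1)$. By Ginibre's inequalities, expectations of monomials lie in $[0,1]$ and are nondecreasing in $\ell$. It follows that $W_h(t)\le1$. Differentiating $\log W_h(t)$ shows that it is nonincreasing in every coupling and field. In particular $W_h\le W_0$. By \eqref{path},
\begin{equation}\label{three}
\begin{gathered}
\Gamma(x,y)=\int W_0\,d\nu_{xy},\qquad m_x=\int W_h\,d\nu_{x*},\\
\Gamma^h(a,b)=\int W_h\,d\nu_{ab}+\int W_h(t)\av{\bar\phi_b}_{h,1-t}\,d\nu_{a*}.
\end{gathered}
\end{equation}

(a) The first bound follows from $W_h\le W_0$. The second follows from \eqref{step} with $P=1$.

(b) Cut the path at its first step $u\to v$ out of $A$. If the first piece has holding times $t'$, the integral over the second piece is $W_0(t')\av{\phi_v\bar\phi_y}_{0,1-t'}\le W_0(t')\Gamma(v,y)$. Now integrate over the first piece.

Cutting instead at the first arrival at $z$ gives, in the same way,
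\begin{equation}\label{cut}
\int_{z\in\omega}W_0\,d\nu_{xy}\le R(x,z)\Gamma(z,y),\qquad
\int_{z\in\omega}W_h\,d\nu_{x*}\le R(x,z)m_z .
\end{equation}
The case $y=z$ shows that $\Gamma\le R$.

(c) The lower bound is monotonicity. For the upper bound, expand $\av{\phi_a^n\bar\phi_b^n}_h$ completely by \eqref{path}. The result is a sum over partial matchings of the factors $\phi_a$ with the factors $\bar\phi_b$. Matched pairs carry $\nu_{ab}$, unmatched factors carry $\nu_{a*}$ or $\nu_{b*}$, and the integrand is $W_h$ of the total time. The perfect matchings contribute at most $[n(a-b)]_0$. Every other term has an unmatched factor of each kind. For each of the $n^2$ choices of two such factors, the terms in which both are unmatched sum to
\[
\iint W_h(t+t')\av{\phi_a^{n-1}\bar\phi_b^{n-1}}_{h,1-t-t'}\,d\nu_{a*}\,d\nu_{b*}
\le\int W_h(t)\av{\bar\phi_b}_{h,1-t}\,d\nu_{a*}\le m_am_b .
\]

(d) Formula \eqref{path} with $x=a$ and $P=\phi_b\bar\phi_o$ gives the bound $f(a)m_b+m_a\Gamma^h(o,b)$. Apply (c) with $n=1$.

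(e) We bound from below the two integrals for $\Gamma^h(a,b)$ in \eqref{three}. Let $\ell^\omega$ be $0$ on the sites of $\omega$ and $1$ elsewhere.

The function $U(\ell)=\log(Z_h(\ell)/Z_0(\ell))=\int_0^1\sum_zh_z\av{\phi_z}_{sh,\ell}\,ds$ is nondecreasing in $\ell$. At $\ell=1$ its derivative in $h_z$ is $m_z$, and its derivative in $K_{zw}$ is $D_{zw}\le m_zm_w$. Switch off the fields and couplings at the sites of $\omega$; the magnetizations only decrease during this process. Thus, when $1-t\ge0$,
\[
1-\frac{W_h(t)}{W_0(t)}\le U(1)-U(\ell^\omega)\le\sum_{z\in\omega}m_z\Big(h_z+\sum_wK_{zw}m_w\Big).
\]
By \eqref{cut} and $\Gamma\le R$, the first integral is at least
\[
\Gamma(a,b)-\sum_zR(a,z)R(b,z)\,m_z\Big(h_z+\sum_wK_{zw}m_w\Big).
\]

For the second integral, note that a path avoiding $\omega$ has at least as much weight in the model on $V\setminus\omega$ as in the model on $V$. So by \eqref{cut},
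\[
\av{\bar\phi_b}_{h,1-t}\ge\av{\bar\phi_b}_{h,\ell^\omega}\ge m_b-\sum_{z\in\omega}R(b,z)m_z .
\]
By \eqref{cut} again, the second integral is at least $m_am_b-\sum_zR(a,z)R(b,z)m_z^2$.
\end{proof}

On $S$, part (a) gives $m\le h\chi/2$. Hence $\beta_\chi\le\beta_c$.

\begin{corollary}\label{c:window}
Let $\Psi\ge0$ and $M(a)=\sum_y\Gamma(a,y)\Psi(y)$. Then
\[
\frac{\partial M(o)}{\partial K_{ab}}\ge\frac12\Big(\sqrt{M(a)f(b)}-\sqrt{M(b)f(a)}\Big)^2 .
\]
\end{corollary}

\begin{proof}
Take the field $2\varepsilon\Psi$. Then $m_a=\varepsilon M(a)+O(\varepsilon^2)$, $X_{ab}=\varepsilon\,\partial M(o)/\partial K_{ab}+O(\varepsilon^2)$ and $m_oD_{ab}=O(\varepsilon^2)$. Put $x=M(a)f(b)$ and $y=M(b)f(a)$. As $\varepsilon\to0$, \eqref{W1} and Lemma \ref{l:paths}(d) give $(x-y)^2\le2(x+y)\,\partial M(o)/\partial K_{ab}$. Finally, $(x-y)^2\ge(x+y)(\sqrt x-\sqrt y)^2$.
\end{proof}

\section{Transience and symmetry breaking}

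\subsection{A finite-size criterion}

We return to infinite volume and a constant field $h>0$. Since $m_a=m$ for all $a$, \eqref{W1} bounds the gradient of $f$. Using $[a+b-o]_h\le1$ and summing, we get
\begin{equation}\label{energy}
\En_k(f)\le\frac{2F}{m^2}+\frac{2^{k+1}\Delta}m .
\end{equation}
The left side does not depend on $h$, so $h$ can be adapted to the scale $k$.

\begin{proposition}\label{p:crit}
There is an absolute constant $C$ with the following property. If $f_k^*(\beta_0)\ge r>0$, then $m^*(\beta)\ge r/10$ for all
\[
\beta>\beta_0+Cr^{-4}\sum_{j\ge k}a_j\log(j-k+2).
\]
\end{proposition}

\begin{proof}
Assume that the sum is finite, and put $\rho=r/2$. For $j\ge k$ and $s\ge0$ define
\[
\tau_j=\inf\{s\ge0:f_j^*(\beta_0+s)>\rho\},\qquad w_j(s)=f_j^*(\beta_0+s)-f^*_{j+1}(\beta_0+s).
\]
Then $0=\tau_k\le\tau_{k+1}\le\dots\le\infty$. If $\beta>\beta_0+\sup_j\tau_j$, Lemma \ref{l:block} applies at every scale and gives $m^*(\beta)\ge\rho/5$. It therefore suffices to bound any number $T$ with $0<T<\sup_j\tau_j$.

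Fix $s\in(0,T)$, and let $n$ be the largest index with $\tau_n<s$. Put $h=2^{-n}/\rho$. By Lemma \ref{l:block}, $m(\beta,h)\ge\rho/5$ for all $\beta\ge\beta_0+s$. Lemma \ref{l:layer}, the bound \eqref{energy} at scale $n+1$, and Lemma \ref{l:budget} give
\[
\sum_{j:\,\tau_j<s}\ \int_s^T\frac{w_j(s')^2}{a_j}\,ds'\le\frac{50}{\rho^2}+\frac5\rho\,2^{n+2}\cdot2h=\frac{90}{\rho^2}.
\]
Integrating over $s\in(0,T)$, we obtain
\begin{equation}\label{weighted}
\sum_{j\ge k}\int_0^T(s-\tau_j)_+\,\frac{w_j(s)^2}{a_j}\,ds\le\frac{90\,T}{\rho^2}.
\end{equation}

Put $\eta_j=T/(2(j-k+2)^2)$, so that $\sum_{j\ge k}\eta_j<T/2$. The points of $(0,T)$ outside all the intervals $[\tau_j,\tau_j+\eta_j]$ form a set of measure at least $T/2$. For such a point $s$, with $n$ as before, we have $\tau_{n+1}>s$. Hence
\[
\sum_{j:\,\tau_j+\eta_j<s}w_j(s)=f_k^*(\beta_0+s)-f^*_{n+1}(\beta_0+s)\ge r-\rho=\rho .
\]
Integrate this, and apply Cauchy--Schwarz together with \eqref{weighted}:
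\[
\frac{\rho T}2\le\sum_{j\ge k}\int_{\tau_j+\eta_j<s<T}w_j(s)\,ds
\le\Big(\frac{90\,T}{\rho^2}\Big)^{1/2}\Big(\sum_{j\ge k}a_j\log\frac T{\eta_j}\Big)^{1/2}.
\]
Since $\log(T/\eta_j)\le3\log(j-k+2)$, this gives $T\le1080\,\rho^{-4}\sum_{j\ge k}a_j\log(j-k+2)$.
\end{proof}

\subsection{Last exit times and spontaneous magnetization}

\begin{theorem}\label{th:order}
Consider any symmetric random walk on a countably infinite amenable group.

(a) If the walk is recurrent, then $\beta_c=\infty$.

(b) There is an absolute constant $C$ such that $m^*(\beta)\ge1/10$ for all $\beta>CI$. In particular, $\beta_c<\infty$ if $\mathbb E\log\log(e^e+L)<\infty$.
\end{theorem}

\begin{proof}
Part (a) is known \cite{BPK,MW}, and we recall the short argument. Let $\varphi$ have finite support, with $\varphi(o)=1$, and put $Y=\sum_a\varphi(a)\,\partial/\partial\theta_a$. In a large finite volume, integration by parts gives $m_o=-\av{\sin\theta_o\,YH}_h$ and
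\[
\av{(YH)^2}_h=-\av{Y^2H}_h\le\beta\En(\varphi)+h\|\varphi\|_2^2 .
\]
Thus $m^*(\beta)^2\le\beta\En(\varphi)$. For a recurrent walk the infimum of $\En(\varphi)$ is zero.

For (b), apply Proposition \ref{p:crit} with $k=0$, $\beta_0=0$ and $r=f(o)=1$, and use Lemma \ref{l:profile}(a).
\end{proof}

\subsection{An infrared bound without reflection positivity}\label{ss:IR}

\begin{theorem}\label{th:IR}
Assume \eqref{FK} with $0<\kappa<1$. Then $\beta_c<\infty$, and there is $C=C(C_0,\kappa)$ such that
\[
f^*_i(\beta)\le\frac{C\,i\,2^{-\kappa i}}{\beta_c-\beta}\qquad\text{for all }\beta<\beta_c\text{ and }i\ge1 .
\]
\end{theorem}

\begin{proof}
Proposition \ref{p:crit} gives $\beta_c\le C$. It also gives the crude bound
\begin{equation}\label{crude}
f_k^*(\beta')^4\le C\,2^{-\kappa k}/(\beta_c-\beta'),\qquad\beta'<\beta_c .
\end{equation}
Put $\delta=\beta_c-\beta$. We may assume $\delta\ge2^{-i}$, since otherwise the claim follows from $f\le1$. Let $k=\lceil5i/\kappa\rceil$ and $h=2^{-3k}$. By \eqref{crude},
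\begin{equation}\label{small}
f^*_k(\beta+\delta/2)\le C2^{-i}.
\end{equation}

\emph{Step 1: the magnetization in the field $h$ is small.} By Lemma \ref{l:budget} there is $\beta'\in[\beta+\delta/4,\beta+\delta/2]$ with $\Delta(\beta',h)\le8h/\delta$. At $\beta'$ put $w=f/\Gamma^h(o,\cdot)$, so that $w_0^*=w(o)=1$. Since $\Gamma^h\ge m^2$, \eqref{W2} gives $(w(a)-w(b))^2\le D_{ab}/m^8$. By Lemma \ref{l:layer},
\[
(1-w_k^*)^2\le C\,\En_k(w)\le C2^k\Delta/m^8\le C2^{-k}/m^8 .
\]
If $w_k^*\le1/2$, this gives $m^2\le C2^{-k/4}$. Otherwise, $f\ge m^2w$ gives $m^2\le2f_k^*(\beta')$. In both cases, by \eqref{small} and monotonicity,
\begin{equation}\label{msmall}
m(\beta+\delta/4,h)^2\le C2^{-i}.
\end{equation}

\emph{Step 2: the energy of the square root.} By \eqref{W1} and Lemma \ref{l:paths}(d), the function $\varphi=\sqrt{f+m^2}$ satisfies
\[
(\varphi(a)-\varphi(b))^2\le\frac{(f(a)-f(b))^2}{f(a)+f(b)+2m^2}\le2\Big(\frac{X_{ab}}m+D_{ab}\Big).
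\]
Hence $\En_k(\varphi)\le2F/m+2^{k+1}\Delta$. By Lemma \ref{l:budget} and $m\ge h/3$, the integral of the right side over $[\beta,\beta+\delta/4]$ is at most $2\log(3/h)+2^{k+2}h\le Ci$. So $\En_k(\varphi)\le Ci/\delta$ at some point of this interval. At that point, \eqref{small} and \eqref{msmall} give $(\varphi_k^*)^2=f_k^*+m^2\le C2^{-i}$. Lemma \ref{l:layer} now yields
\[
f_i^*(\beta)\le(\varphi_i^*)^2\le2(\varphi_k^*)^2+2\En_k(\varphi)\sum_{j\ge i}a_j\le C2^{-i}+C\,i\,2^{-\kappa i}/\delta .
\]
The second term absorbs the first, because $\delta\le\beta_c\le C$.
\end{proof}

\section{Sharpness of the transition}

\subsection{Walks of degree greater than one}

We first show that a square summable two-point function becomes summable at any higher temperature.

\begin{proposition}\label{p:bubble}
Suppose that the support of $J$ generates an infinite subgroup, and that $\sum_yf_{\beta_1}(y)^2<\infty$. Then $\chi(\beta_0)<\infty$ for every $\beta_0<\beta_1$.
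\end{proposition}

\begin{proof}
We spend the difference $\beta_1-\beta_0$ on weak links between distant sites, where Lemma \ref{l:paths}(e) is effective. The comparison is made by identifying vertices, a device also used in \cite{EL}.

\emph{Step 1: an auxiliary model.} Put
\[
\bar R(x,y)=\delta_{xy}+\tfrac12\beta_1\sum_w\Gamma_{\beta_1}(x,w)J_{wy}.
\]
This kernel is left invariant and $\bar R(o,\cdot)\in\ell^2(S)$. So $\sum_y\bar R(o,y)\bar R(s,y)\to0$ as $s$ leaves finite sets. Fix $s=s_1\cdots s_n\ne o$, with $n\ge2$ and all $J(s_i)>0$, such that
\begin{equation}\label{overlap}
(4+\beta_1)\sum_y\bar R(o,y)\bar R(s,y)\le\tfrac12 .
\end{equation}
Then fix $\varepsilon\in(0,1)$ with $2n\varepsilon\le(\beta_1-\beta_0)\min_iJ(s_i)$.

Start from the couplings $\beta_0J$ on $S$. Join each $x\in S$ to $xs$ by a chain of $n$ edges through new vertices $(x,1),\dots,(x,n-1)$. The first $n-1$ edges have coupling $\varepsilon$, and the last has coupling $\tau\in[0,\varepsilon]$. Put a field $h\in(0,1]$ on $S$ only. As finite volumes take finite subsets of $S$, with the chains that have both ends in them.

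Let $\bar m=\bar m(\tau,h)\ge h/3$ be the infinite-volume magnetization on $S$, and put $\Phi_\tau=\int_0^h\bar m(\tau,h')\,dh'$. Then $\Phi_\tau\le h\bar m$. At $\tau=0$ the chains integrate out, so $\Phi_0=\Phi(\beta_0,h)$. The F\o lner argument of Lemma \ref{l:budget} gives
\begin{equation}\label{Phi}
\Phi_\tau-\Phi_0=\int_0^\tau D_{(o,n-1),\,s}\;d\tau' .
\end{equation}

\emph{Step 2: the two ends of a chain.} Let $\pi(x,i)=xs_1\cdots s_i$, and let $\pi$ be the identity on $S$. At most $2n$ chain edges are mapped to any given pair $\{a,b\}$. So identifying each vertex with its image produces couplings at most $\beta_1J$. In the auxiliary model we therefore have $\Gamma(u,v)\le\Gamma_{\beta_1}(\pi u,\pi v)$, and
\[
\sum_wK_{zw}\le\beta_1,\qquad\sum_{z:\,\pi z=y}R(x,z)\le\bar R(x,y)\quad(x,y\in S).
\]
By Lemma \ref{l:paths}(a) and $\varepsilon<1$, the largest magnetization in a finite volume is attained on $S$. Hence $m_z\le\bar m$ for every vertex $z$. Apply Lemma \ref{l:paths}(e), use $h\le3\bar m$ and \eqref{overlap}, and pass to infinite volume. The result is
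\[
D_{os}\ge\bar m^2/2 .
\]

\emph{Step 3: the last edge.} Given the angles on $S$, the conditional mean of $\cos(\theta_{(o,n-1)}-\theta_s)$ does not depend on $h$. It is a smooth function of $(\tau,\theta_o-\theta_s)$, even in the angle. Write it as $\sum_{l\ge0}\psi_l(\tau)\cos l(\theta_o-\theta_s)$. At $\tau=0$ it equals $\xi\cos(\theta_o-\theta_s)$ for some $\xi>0$. By smoothness there is $\tau_0\in(0,\varepsilon]$, independent of $h$, such that
\[
\sum_ll^2|\psi_l(\tau)-\psi_l(0)|\le\xi/4\qquad\text{for }\tau\le\tau_0 .
\]
For these $\tau$, Lemma \ref{l:paths}(c) and Step 2 give
\[
D_{(o,n-1),\,s}\ge\xi D_{os}-\frac\xi4\bar m^2\ge\frac\xi4\bar m^2\ge\frac{\xi\,\Phi_\tau^2}{4h^2}.
\]
By \eqref{Phi}, the derivative of $1/\Phi_\tau$ is at most $-\xi/(4h^2)$ almost everywhere on $[0,\tau_0]$. Hence
\[
\Phi(\beta_0,h)\le\frac{4h^2}{\xi\tau_0}\qquad\text{for all }h\le1 .
\]
On the other hand, for each finite $V\ni o$ we have $\Phi(\beta_0,h)\ge\frac14h^2\sum_y\Gamma_V(o,y)+o(h^2)$ as $h\to0$, where $\Gamma_V$ is the two-point function in $V$. Thus $\chi(\beta_0)\le16/(\xi\tau_0)$.
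\end{proof}

\begin{theorem}\label{th:sharp}
For every symmetric random walk of degree $\gamma>1$ on a countable amenable group, $\beta_\chi=\beta_c<\infty$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:profile}(b), \eqref{FK} holds with some $\kappa\in(1/2,1)$. For $\beta<\beta_c$, Theorem \ref{th:IR} gives $\sum_yf(y)^2\le\sum_i2^i(f_i^*)^2<\infty$. Proposition \ref{p:bubble} now gives $\beta_\chi\ge\beta_c$.
\end{proof}

\begin{remark}
If $J$ has finite support, iteration of Lemma \ref{l:paths}(b) turns finite susceptibility into exponential decay in the word metric \cite{Si}. In this case Theorem \ref{th:sharp} gives exponential decay for all $\beta<\beta_c$.
\end{remark}

\subsection{Walks with long jumps}

Let $S$ be Abelian, written additively. Let $\|\cdot\|$ be a symmetric subadditive function on $S$ with $\|o\|=0$ and $\|x\|\ge1$ for $x\ne o$. Put $B_R=\{x:\|x\|\le R\}$. The sign $\asymp$ means that the ratio of the two sides is bounded away from $0$ and $\infty$.

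\begin{theorem}\label{th:long}
Suppose that $|B_R|\asymp R^d$ for $R\ge1$, and that $J(x)\asymp\|x\|^{-d-\alpha}$ for $x\ne o$, where $0<\alpha<\min(1,d)$. Then $\beta_\chi=\beta_c<\infty$.
\end{theorem}

\begin{proof}
If $|A|\le v$, then a ball of radius $Cv^{1/d}$ about any $a\in A$ contains at least $v$ points outside $A$. So $\sum_{b\notin A}J_{ab}\ge cv^{-\alpha/d}$, and therefore $\lambda(v)\ge cv^{-\alpha/d}$. Thus \eqref{FK} holds with $\kappa=1-\alpha/d$, and $\beta_c<\infty$.

Suppose that $\beta_0<\beta_1<\beta_c$ and $\chi(\beta_0)=\infty$. Put $\chi_R=\sum_{B_R}f$. We claim that, uniformly in $\beta\in[\beta_0,\beta_1]$ and $R\ge1$,
\begin{equation}\label{two}
cR^\alpha\le\chi_R\le CR^\alpha\log(R+1).
\end{equation}
The upper bound follows by summing the bound of Theorem \ref{th:IR}.

For the lower bound, let $A$ be finite and $x\in A$. Put $\sigma=\frac\beta2\sum_{u\in A,\,v\notin A}\Gamma(x,u)J_{uv}$. Apply Lemma \ref{l:paths}(b) to the translates of $A$. It shows that the largest row sum $\chi'$ of any finite-volume two-point function satisfies $\chi'\le|A|+\sigma\chi'$. Since $\chi=\infty$, we must have $\sigma\ge1$. Take $A=B_r$ with $R\le r\le2R$, and sum over $x\in A$:
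\[
|B_R|\le\frac\beta2\,\chi_{4R}\sum_{u\in B_r,\,v\notin B_r}J_{uv}.
\]
The average of the last sum over $r\in[R,2R]$ is at most $|B_{2R}|\sum_sJ(s)\min(1,\|s\|/R)$. This is at most $CR^{d-\alpha}$, because $\alpha<1$. So \eqref{two} holds.

We now show that each scale contributes a fixed amount to the logarithmic derivative of a smoothed susceptibility. Let $q$ be a large constant and $R=q^n$. Put $M(a)=\sum_y\Gamma(a,y)e^{-\|y\|/R}$. Since $S$ is Abelian, $e^{-1}\le M(a)/M(o)\le e$ on $B_R$. By \eqref{two},
\begin{equation}\label{M}
cR^\alpha\le M(o)\le CnR^\alpha .
\end{equation}
Corollary \ref{c:window} and Fatou's lemma give
\begin{equation}\label{growth}
\log\frac{M_{\beta_1}(o)}{M_{\beta_0}(o)}\ge\int_{\beta_0}^{\beta_1}\frac1{2M(o)}\sum_{\{a,b\}\subset B_R}J_{ab}\Big(\sqrt{M(b)f(a)}-\sqrt{M(a)f(b)}\Big)^2d\beta .
\end{equation}
Since $(\sqrt x-\sqrt y)^2\ge x/2-y$, each square is at least $M(o)(f(a)-15f(b))/(2e)$.

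For $0\le i<n$ consider the pairs with $a\in B_{q^i}$ and $b\in A_i=B_{q^{i+1}}\setminus B_{q^i}$. These families of pairs are disjoint, and on the $i$-th one $J_{ab}\ge cq^{-(i+1)(d+\alpha)}$. Since $\alpha<d$, we can fix $q$ so that $|A_i|\ge30q^\alpha|B_{q^i}|$ for all $i$. With $y_i=q^{-i\alpha}\chi_{q^i}$,
\[
\sum_{a\in B_{q^i},\,b\in A_i}\big(f(a)-15f(b)\big)\ge|A_i|\,q^{i\alpha}\,(y_i-y_{i+1}/2).
\]
The squares are also nonnegative. So the integrand in \eqref{growth} is at least $c\sum_{i<n}z_i$, where $z_i=(y_i-y_{i+1}/2)_+$.

Iterating $y_i\le z_i+y_{i+1}/2$ gives $y_i\le\sum_{j=i}^{n-1}2^{i-j}z_j+2^{i-n}y_n$. By \eqref{two}, $y_i\ge c$ and $y_n\le Cn$. Summing over $i\le n/2$ shows that $\sum_{i<n}z_i\ge cn$ for large $n$. Thus the left side of \eqref{growth} is at least $c(\beta_1-\beta_0)n$. By \eqref{M} it is at most $\log(Cn)$. This is a contradiction for large $n$.
\end{proof}

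\section{Examples}

\subsection{Hierarchical random walks}

The hierarchical group $\Omega_N$ is the direct sum of countably many copies of $\Z/N\Z$, and $|x|$ is the index of the last nonzero coordinate of $x$. The $r_j$-random walk chooses a distance $j$ with probability $r_j>0$ and jumps to a uniform point at that distance. By \cite[(3.1.5), (3.1.6)]{DGW},
\[
p_t=(N-1)\sum_{j\ge1}N^{-j}e^{-h_jt},\qquad h_j\asymp\sum_{i\ge j}r_i .
\]

\begin{corollary}
For the $r_j$-random walk,
\[
\beta_c=\infty\quad\text{if}\quad\sum_j\frac1{N^jh_j}=\infty,\qquad\qquad
\beta_c<\infty\quad\text{if}\quad\sum_j\frac{\log(j+1)}{N^jh_j}<\infty .
\]
\end{corollary}

\begin{proof}
The first condition is recurrence. Under the second, $1/h_j\le CN^j$. Jensen's inequality then gives $\int_0^\infty e^{-h_jt}\log\log(e^e+t)\,dt\le Ch_j^{-1}\log(j+1)$. Apply Theorem \ref{th:order}.
\end{proof}

\begin{example}
The walks of \cite[Example 3.2.6]{DGW} have $h_j\asymp j^bN^{-j/\mu}$, with $b\ge0$ and $\mu>0$, and their degree is $\mu-1$. The rotators order at low temperature if and only if $\mu>1$, or $\mu=1$ and $b>1$. This is exactly the condition for transience.
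\end{example}

\begin{example}
The $c^j$-random walk has $r_j$ proportional to $(c/N)^j$, where $0<c<N$, and its degree is $\log c/\log(N/c)$. For $c\le1$ it is recurrent, so $\beta_c=\infty$. For $1<c<N$, put $\|x\|=N^{|x|}$ for $x\ne o$. Theorem \ref{th:long} applies with $d=1$ and $\alpha=1-\log c/\log N$. Hence $\beta_\chi=\beta_c<\infty$ for every positive degree. The same holds for any symmetric jump law comparable to this one, even if it is not a function of the distance.
\end{example}

\subsection{Euclidean lattices and finitely generated groups}

\begin{example}
Every irreducible symmetric walk on $\Z^d$ has $p_t=O(t^{-d/2})$. The same is true on a finitely generated amenable group whose balls have volume at least $cR^d$ (see \cite{Wo}). So Theorem \ref{th:IR} holds with $\kappa=1-2/d$ for $d\ge3$. For $d\ge5$ the transition is sharp for every such walk, whatever the range or shape of its jumps.
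\end{example}

\begin{example}
Let $J(x)\asymp|x|^{-d-\alpha}$ on $\Z^d$, with $0<\alpha<2$. The degree is $d/\alpha-1$, and Theorems \ref{th:sharp} and \ref{th:long} give sharpness for $\alpha<\max(1,d/2)$. On $\Z$ this is the whole range of $\alpha$ in which there is an ordered phase.
\end{example}

\end{document}
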